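\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\cH{\mathcal{H}}
\def\cW{\mathcal{W}}
\def\cN{\mathcal{N}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\Diff{\mathrm{Diff}}
\def\Map{\mathrm{Map}}
\DeclareMathOperator{\hocolim}{hocolim}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Fold maps, Heegaard splittings and the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For each closed oriented $3$-manifold $M$ we determine the homology of the space of Heegaard surfaces in $M$ in the limit of large genus. It is the homology of the space of pointed maps $M\to S^3$ of degree zero. For $M=S^3$ it follows that the plus construction on the classifying space of the stable Goeritz group is $\Omega^3_0S^3$. In particular, that group is rationally acyclic.

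The proof carries the fold map approach of Madsen and Weiss over to surfaces embedded in a $3$-manifold.
\end{abstract}
\maketitle

\section{Introduction}

A surface in a closed connected oriented $3$-manifold $M$ is a \emph{Heegaard surface} if it divides $M$ into two handlebodies. Equivalently, it is a level set of a Morse function that separates the critical points of indices $0,1$ from those of indices $2,3$. Fix a ball in $M$, and let $\cH_g(M)$ be the space of cooriented Heegaard surfaces of genus $g$ that meet the ball in its equatorial disc. Adding an unknotted handle next to the ball gives a sequence
\[
\cdots\longrightarrow \cH_g(M)\longrightarrow \cH_{g+1}(M)\longrightarrow\cdots,
\]
whose homotopy colimit we denote by $\cH_\infty(M)$. By the theorem of Reidemeister and Singer \cite{Re,Si}, this space is connected. Loops of Heegaard surfaces appear in the naturality of Heegaard Floer homology \cite{JTZ} and in the Powell conjecture, which Scharlemann proved stably \cite{Sch}. Johnson and McCullough \cite{JM} related the homotopy groups of spaces of Heegaard surfaces to diffeomorphism groups and Goeritz groups. To our knowledge, the higher homology of $\cH_\infty(M)$ has not been determined for any $M$.

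A Heegaard surface is the zero set of a function $f$ for which the $1$-jet $(f,df)$ never vanishes. A trivialization of $TM$ turns the jet into a map $M\to S^3$. Translating by means of the group structure of $S^3$, we obtain a map from $\cH_\infty(M)$ to the space $\Map_0(M,S^3)$ of pointed maps of degree zero.

Our main result extends the Reidemeister--Singer theorem to all degrees.

\begin{theorem}[Stable Homology Theorem]\label{main}
For every closed connected oriented $3$-manifold $M$, the map
\[
\cH_\infty(M)\longrightarrow \Map_0(M,S^3)
\]
induces an isomorphism in integral homology.
\end{theorem}

The theorem also holds for sutured manifolds (Theorem~\ref{general}), and the proof needs this generality. It is a statement about the limit; we do not obtain a stable range.

Let $\cG_g$ be the \emph{Goeritz group} of the $3$-sphere relative to a ball. It consists of those mapping classes of a genus $g$ surface with one boundary component that extend over both handlebodies of the standard splitting. Put $\cG_\infty=\bigcup\cG_g$. The following is an analogue of the Barratt--Priddy--Quillen theorem in which the unstable homotopy groups of $S^3$ replace the stable stems.

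\begin{theorem}\label{goeritz}
There is a homotopy equivalence $B\cG_\infty^+\simeq\Omega^3_0S^3$. In particular, $H_k(\cG_\infty;\Z)$ is finite for all $k>0$, and $H_1(\cG_\infty;\Z)=\Z/2$.
\end{theorem}

The closest earlier results are the theorems of Madsen and Weiss on mapping class groups \cite{MW}, of Galatius on automorphisms of free groups \cite{Ga}, and of Cantero and Randal-Williams on surfaces in simply connected manifolds of dimension at least five \cite{CR}. Our starting point was the retraction theorem of Sadykov \cite{Sad}: in even relative dimension, the spectrum of fold maps retracts onto the spectrum of definite fold maps. Theorem~\ref{main} may be viewed as an embedded counterpart in relative dimension two. Together with McDuff's theorem \cite{Mc}, it says that Heegaard surfaces have the same stable homology as the unions of small spheres created by critical points of index zero.

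The plan of the proof is that of \cite{MW} and \cite{EGM}. We allow the surfaces to pass through saddles, so that generic families become fold maps. Such surfaces satisfy an h-principle (Section~\ref{s:h}). We then show that a family can be made Heegaard while its Heegaard members stay fixed (Sections~\ref{s:prop} and~\ref{s:def}). This is the main new step, and general position does not suffice for it, since tunnels in a $3$-manifold can be knotted. Section~\ref{s:stab} supplies a substitute for Harer stability.

\subsection*{Applications}
In Section~\ref{s:ex} we compute the rational cohomology of $\cH_\infty(M)$ and describe the homology of the stable Goeritz group of an arbitrary $M$.

\section{Spaces of functions with prescribed singularities}

In this section we introduce the spaces that will be compared.

\subsection{Heegaard surfaces}
A \emph{sutured manifold} is a compact connected oriented $3$-manifold $Y$ with non-empty boundary, together with a function $f_0$ on $\partial Y$ which has $0$ as a regular value and vanishes somewhere on each boundary component. Put $P=f_0^{-1}(0)$ and $\partial_\pm Y=\{\pm f_0\ge0\}$, and extend $f_0$ cylindrically over a collar. All functions on $Y$, unless stated otherwise, agree with $f_0$ near $\partial Y$. For such a function $f$ we write
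\[
\Sigma=f^{-1}(0),\qquad V_\pm=\{\pm f\ge 0\}.
\]
We call $f$ \emph{regular} if $0$ is a regular value. The regular functions with given $V_\pm$ form a convex set, so the space $\cN(Y)$ of regular functions is a model for the space of separating surfaces. The jet map $f\mapsto(f,df)$ embeds it in the space $\Gamma(Y)$ of nowhere zero sections of $\R\oplus T^*Y$ that agree with $(f_0,df_0)$ near $\partial Y$.

\begin{definition}
A regular function is \emph{Heegaard} if both pairs $(V_\pm,\Sigma)$ are $1$-connected. The space of Heegaard functions is denoted by $\cH(Y)$.
\end{definition}

This is the usual notion. Indeed, $\Sigma$ is then connected, and $V_\pm$ is obtained from $\partial_\pm Y\times I$ by attaching $1$-handles, by the loop theorem, \cite[Theorem 10.2]{He} and the Poincar\'e conjecture. In particular, $V_\pm$ is a handlebody.

A \emph{tangle} is a finite set of disjoint proper arcs. It is \emph{trivial} in a pair $(V,F)$, where $F\subset\partial V$, if its arcs cobound disjoint discs with arcs in $F$. If $F$ is not mentioned, then $F=\partial V$.

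\begin{lemma}\label{ops}
A $1$-connected pair $(V,F)$, not necessarily connected, remains $1$-connected after
\begin{itemize}
\item deleting discs from the interior of $F$;
\item gluing two discs in $F$ together and deleting their interiors from $F$, or attaching a $0$-handle or a $1$-handle to $F$;
\item removing a neighborhood of a trivial tangle, whether or not the resulting tubes are added to $F$.
\end{itemize}
\end{lemma}
\begin{proof}
The first two claims follow from the van Kampen theorem. For the third, cut along the trivializing discs. This shows that, up to homotopy, the operation deletes discs from $F$ and attaches the same arcs to $F$ and to $V$. Adding the tubes to $F$ preserves $1$-connectedness.
\end{proof}

A \emph{bubble} is a standard genus one Heegaard surface in a small ball. Fix a base point in $P$. Attaching a collar with a bubble at the base point defines the \emph{stabilization} $t$, a self-map of the pair $(\Gamma(Y),\cH(Y))$. The components of $\Gamma(Y)$ form a torsor over $H^3(Y,\partial Y)=\Z$. The map $t$ is a homotopy equivalence of $\Gamma(Y)$. It shifts the components by one, because it changes $\chi(V_-)$ by $-1$. Hence
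\[
R_j(Y)=H_j(\Gamma(Y),\cH(Y))[t^{-1}]
\]
is a graded module over $\Z[t^{\pm1}]$ in which $t$ has degree one.

\begin{theorem}\label{general}
For every sutured manifold $Y$ and every $j$, we have $R_j(Y)=0$.
\end{theorem}

Theorem~\ref{main} is the case where $Y$ is $M$ minus a ball and $P$ is the equator.

\subsection{Saddles}
Fix an immersion $Y\to\R^3$; it exists because $Y$ is oriented and has boundary. We use it to define coordinates $(x,y,z)$, and call the $z$-direction \emph{vertical}. Let $Q=\mathrm{diag}(-1,-1,1)$, and let $\Omega$ be the open convex cone of matrices $B$ with $\|B-\lambda Q\|<\lambda/2$ for some $\lambda>0$.

Let $h\cW(Y)$ be the space of sections $(\phi_0,\phi_1)$ of $\R\oplus T^*Y$, standard near $\partial Y$, such that the derivative of $\phi_1$ lies in $\pm\Omega$ at each zero of the section. Let $\cW(Y)$ be the space of functions whose jets lie in $h\cW(Y)$. The zero set of such a function has a finite set $S$ of singular points, called \emph{saddles}, modeled on $z^2=x^2+y^2$. For a generic family in $\cW(Y)$, the union of the zero sets projects to the parameter space by a fold map.

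A saddle has two resolutions. The \emph{closed} one has two sheets, which are joined by a short vertical segment. The \emph{drilled} one is obtained by removing a neighborhood of this segment from the side containing it.

Let $\cW_H(Y)\subset\cW(Y)$ consist of the functions for which both pairs $(V_\pm\setminus S,\Sigma\setminus S)$ are $1$-connected. By the van Kampen theorem, both resolutions of a saddle preserve this condition. Hence $\cW_H(Y)$ is open.

Deleting small balls around $S$ gives a sutured manifold $Y_S$. Each new boundary sphere is divided into an annulus and two discs.

\begin{lemma}\label{ss}
There is a spectral sequence converging to $H_*(h\cW(Y),\cW_H(Y))$ in which $E^1_{r,j}$ is the $j$-th homology group, with coefficients twisted by a sign, of a pair of spaces fibered over the space of signed configurations $S$ of $r$ points. The fiber is $(\Gamma(Y_S),\cH(Y_S))$. On the homology of a fiber, the differential $E^1_{1,j}\to E^1_{0,j}$ is the difference of the two resolutions. The same holds with $\cW$ and $\cN$ in place of $\cW_H$ and $\cH$.
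\end{lemma}
\begin{proof}
Filter by the open sets of sections with at most $r$ zeros, as in \cite{Va}. The sections with exactly $r$ zeros form a submanifold of codimension $r$. Its normal coordinates are the values of $\phi_0$ at the $r$ nearby zeros of $\phi_1$, and adding bump functions gives a tubular neighborhood. The same coordinates serve for functions. Now apply the Thom isomorphism. Since $\Omega$ is convex, the germs at the zeros can be made standard, which identifies the fibers.
\end{proof}

\subsection{A contractibility criterion}
The next lemma is taken from the proof of \cite[Theorem 5.6]{GR2}.

\begin{lemma}\label{disc}
Let $U$ be a metrizable space, and let $A_p\subset U^{p+1}$ be open sets closed under deleting entries. For a simplex $\sigma$, possibly empty, let $L_\sigma$ be the semi-simplicial set of all $\tau$ such that $(\sigma,\tau)$ is a simplex. If every $L_\sigma$ is contractible, then $\|A_\bullet\|$ is weakly contractible.
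\end{lemma}
\begin{proof}
Let $D_{p,r}$ be the set of simplices $(\sigma,\tau)\in A_{p+r+1}$, with the discrete topology in the variable $\tau$. The map $\|D_{p,\bullet}\|\to A_p$ is a microfibration with contractible fibers, and hence a weak equivalence \cite[Proposition 2.8]{GR2}. Sliding from $\sigma$ to $\tau$ shows that the resulting weak equivalence $\|D_{\bullet,\bullet}\|\to\|A_\bullet\|$ factors up to homotopy through $\|L_\emptyset\|$.
\end{proof}

\section{Functions with saddles}\label{s:h}

In this section we prove an h-principle by the delooping method of \cite{GR1,R1,Ku}.

\begin{theorem}\label{hp}
The jet map $\cW(Y)\to h\cW(Y)$ is a homology isomorphism.
\end{theorem}

Choose a disc $D\subset\partial Y$ whose boundary meets $P$ transversally in a non-empty set. Let $\cC$ be the following category. Its objects are the regular functions on $D$ that equal $f_0$ near $\partial D$. Its morphisms are the regular functions on the cylinders $D\times[0,s]$ that are cylindrical near the boundary.

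Extend the framing of $Y$ to $D\times[0,\infty)$ by translation. For an object $g$, let $F(g)$ be the space of pairs $(s,f)$, where $f$ is a function on $Y\cup D\times[0,s]$ which has only saddles on its zero set and is cylindrical and equal to $g$ near the end. Gluing makes $F$ a functor on $\cC$. Comparison of strata as in Lemma~\ref{ss} shows that $\cW(Y)\to F(f_0)$ is a homology isomorphism. Define $h\cC$ and $hF$ in the same way, using sections in place of functions.

\begin{lemma}\label{invert}
Two morphisms with the same source and target induce homotopic maps on $F$. The same is true for $hF$.
\end{lemma}
\begin{proof}
It suffices to join the two morphisms by a path of functions with only saddles. Along a generic path, the zero set passes through finitely many Morse singularities. An indefinite one can be made a saddle in our sense by a local isotopy. A definite one is the birth or death of a sphere. The zero set is never empty, as it meets $\partial D\times[0,s]$. So we may replace a birth by pushing out a finger of the zero set and pinching off its tip, and a death by the reverse move.

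Two formal morphisms differ up to homotopy only by a degree, and passing through a zero changes the degree by one.
\end{proof}

\begin{lemma}\label{slice}
Let $Z$ be a compact connected $3$-manifold with $D\subset\partial Z$ and with given regular boundary values outside $D$. Consider the functor on $\cC$ of regular functions on $Z\cup D\times[0,s]$, and the functor on $h\cC$ of nowhere zero sections. The jet map induces a weak equivalence between their homotopy colimits. It also induces a weak equivalence $B\cC\to Bh\cC$.
\end{lemma}
\begin{proof}
Let $E$ be the space of regular functions on $Z\cup D\times[0,\infty)$ with the weak topology. For $f\in E$, the numbers $s$ for which $f|D\times\{s\}$ is regular form an open dense set, by Sard's theorem. Hence $E$ is weakly equivalent to the realization of the semi-simplicial space of functions with such slices $s_0<\dots<s_p$. Make the functions cylindrical near the slices, and push the part beyond $s_p$ to infinity. This identifies the semi-simplicial space, up to levelwise equivalence, with the bar construction for the homotopy colimit; cf.\ \cite[Theorems 3.9 and 3.10]{GR1}. The same argument applies to sections, and to $D\times\R$.

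Regularity is an open and diffeomorphism invariant condition on the $1$-jet. The manifolds in question are connected and have an open end. Thus the lemma follows from Gromov's parametric h-principle for open manifolds, taken relative to the boundary \cite[\S7.2]{EM}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hp}]
By Lemma~\ref{invert}, every morphism acts by a homotopy equivalence, with inverse given by the reflected morphism. We therefore have a map from the fiber sequence
\[
F(f_0)\longrightarrow\hocolim F\longrightarrow B\cC
\]
to its formal analogue. By the same lemma, in both sequences the fundamental group of the base acts trivially on the homology of the fiber. The map of bases is a weak equivalence by Lemma~\ref{slice}.

Filter the total spaces by the number of zeros, as in Lemma~\ref{ss}. The strata fiber over spaces of configurations in $Y\cup D\times[0,\infty)$. On the fibers we have the map of Lemma~\ref{slice}, where $Z$ is the complement of balls around the zeros. So the map of total spaces is a homology isomorphism. The theorem follows from Zeeman's comparison theorem.
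\end{proof}

\section{Properties of handlebodies}\label{s:prop}

In this section we prove two geometric lemmas. The first says that drilling along sufficiently many vertical lines produces handlebodies, and that all further vertical tunnels are then unknotted. The idea is related to flow spines \cite{Is}.

Let $\rho$ be a function on $Y$ that is positive near $\partial Y$, and put $N=\{\rho\le0\}$. A \emph{vertical segment} of $N$ is a component of the intersection of $N$ with the preimage of a vertical line, which is transverse to $\partial N$ at its ends. We call $\rho$ \emph{tame} if
\begin{itemize}
\item its zero set has finitely many points over each vertical line;
\item it has finitely many critical zeros, and at each of them the Hessian takes a positive value on every vertical plane.
\end{itemize}

\begin{lemma}\label{columns}
Let $\rho$ be tame, and let $Z\subset\R^2$ have measure zero. Then there are a finite set $L\subset\R^2\setminus Z$, whose vertical lines are transverse to the zero set, and a $C^2$-neighborhood of $\rho$ with the following property. Let $\rho'$ be a regular function in this neighborhood, and let $\tau$ be the tangle of all vertical segments of $N'=\{\rho'\le0\}$ over $L$. Then $N'\setminus\tau$ is a union of handlebodies, and every tangle of other vertical segments is trivial in it.
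\end{lemma}
\begin{proof}
Fix $u\in\R^2$. There are finitely many zeros over $u$. Choose a family of parallel vertical planes, called \emph{slices}, that is not tangent to the zero set at any regular zero over $u$. Each zero over $u$ then lies in a small box in which the restriction of $\rho$ to a slice has no local maximum. At a critical zero this follows from the condition on the Hessian. The property persists for all $\rho'$ close to $\rho$.

Choose a convex neighborhood $O_u$ of $u$ so small that, for such $\rho'$, all zeros over $O_u$ lie in these boxes, and each component of $N'$ over $O_u$ lies in an embedded box $O_u\times J$. We claim that, over any convex polygon in $O_u$, a generic slice meets $N'$ in a union of discs. Otherwise some component of the intersection has an inner boundary circle. This circle consists of zeros, so it lies in one of the small boxes. It surrounds a positive local maximum of $\rho'$ on the slice, which is impossible.

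Finitely many sets $O_u$ cover the projection of $N$. Choose a fine generic grid whose squares are subordinate to this cover. We may assume that the vertical walls over its edges, and the lines over its vertices, miss the critical zeros and are transverse to the zero set. We may also assume that $Z$ misses the vertices and has measure zero in each edge. Each wall meets $N$ in a planar surface. Let $L$ consist of the vertices together with one line through each hole of each of these surfaces. Then $\tau$ cuts the surfaces into discs, and this remains so for $\rho'$ close to $\rho$.

Thus $N'\setminus\tau$ is obtained by gluing, along disjoint discs, the parts $C$ of $N'$ over the squares. A small perturbation of $\rho'$ changes everything by an isotopy. So we may assume that the slices of $C$ change at finitely many levels, and only by births, deaths and single band moves. As the generic slices are unions of discs, finitely many of them cut $C$ into balls. Hence $C$, and therefore $N'\setminus\tau$, is a union of handlebodies.

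Finally, move the additional vertical segments slightly, so that they lie in distinct generic slices and off the walls. Each of them divides a disc, and one half of the disc trivializes it in $C$. These half-discs are disjoint, and their boundaries can be pushed off the gluing discs.
\end{proof}

The second lemma will let us shrink a family of handlebodies to the empty set.

\begin{lemma}\label{sweep}
Let $X_b$ be a smooth bundle of handlebodies over a compact manifold. There is a smooth family of functions $\rho_b\colon X_b\to(-\infty,0]$ with regular zero set $\partial X_b$ such that, at every critical point, the Hessian is positive definite on some $2$-plane.
\end{lemma}
\begin{proof}
Let $X$ be a handlebody. We construct a weakly contractible $\Diff(X)$-space with an equivariant map to the space of such functions on $X$. The associated bundle has a section, and smoothing its image proves the lemma.

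A \emph{complete system} is a non-empty finite set of disjoint proper discs that cut $X$ into balls. Parallel and inessential discs are allowed. Let $A_p$ be the space of $(p+1)$-tuples of disjoint complete systems. We first show that $\|A_\bullet\|$ is weakly contractible, by Lemma~\ref{disc} and disc surgery as in \cite{McC,Gi}.

If $\sigma$ is non-empty, any finite part of $L_\sigma$ is coned off by a close parallel copy of an entry of $\sigma$. For a finite part of $L_\emptyset$, choose a complete system $\Delta$ transverse to all its vertices. Each curve of intersection cuts a disc or a half-disc off $\Delta$. Take such a piece of least area, belonging to a vertex $v$. Its interior misses $v$ and all neighbors of $v$. Surger $v$ along it, keep all resulting discs, discard a sphere if one arises, and push the result off $v$. The new system is complete, is disjoint from $v$ and its neighbors, and meets $\Delta$ in fewer curves. Repeating this, we move the finite complex into the star of $\Delta$.

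Now let $A'_p$ be the space of points of $A_p$ equipped with
\begin{itemize}
\item disjoint collars of all the discs;
\item a hyperbolic structure on $X$, with conformal boundary $\partial X$, in which all the parallel discs of the collars are totally geodesic;
\item for each of the $p+1$ systems, an interior point in each of its complementary balls.
\end{itemize}
We claim that $A'_p\to A_p$ is a weak equivalence. The structures on a collar, or on its germ along a face, form a contractible space by Smale's theorem on $\Diff(D^2)$. A structure on a complementary ball is an identification with the complement of disjoint round caps in the unit ball, taken modulo M\"obius transformations. Configurations of round caps and of smooth caps have the same homotopy type. So the space of such structures is equivalent to the quotient of $\Diff(D^3)$ by the M\"obius group, which is contractible by \cite{H2}. This proves the claim.

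For each system we define a function $r$ on the interior of $X$. On a complementary ball with chosen point $o$, take $\cosh d(\cdot,o)$. It is strictly convex, and it extends over the adjacent collars. Across each collar, interpolate between the two functions by a cutoff that depends only on the collar coordinate. Then $r$ is strictly convex outside the collars of its system, and on each geodesic disc of these collars.

At a point of $\|A'_\bullet\|$ with barycentric coordinates $\lambda_i$, form $r=\sum\lambda_ir_i$. The collars are disjoint, so through every point there is a piece of a geodesic plane on which all the $r_i$ are strictly convex. Hence the Hessian of $r$ is positive on a $2$-plane at each critical point. In the ball model each $\cosh d(\cdot,o)$ is a positive smooth function divided by $1-|x|^2$. Therefore $\rho=-1/r$ extends smoothly over $\partial X$ and has the required properties.
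\end{proof}

\section{Deformation theorem}\label{s:def}

The whole of this section is devoted to the following result.

\begin{theorem}\label{deform}
The homomorphism
\[
H_*(\cW(Y),\cH(Y))\longrightarrow H_*(\cW(Y),\cW_H(Y))
\]
is zero.
\end{theorem}

A \emph{tunnel} is an embedded arc in $V_+$ or $V_-$ that meets $\Sigma$ only at its ends, transversally and at regular points, and that has a marked interior point with vertical tangent. It defines a path in $\cW(Y)$ with parameter $\lambda\in[0,1]$, supported in a thin tube around the arc. Along this path two fingers of $\Sigma$ advance along the arc, touch at the marked point in a saddle, and open up. At $\lambda=1$ the tunnel is drilled. The construction works for compact families of disjoint tunnels, with an independent parameter for each tunnel.

\begin{proof}[Proof of Theorem~\ref{deform}]
Every relative homology class is carried by a smooth family $(B,A)\to(\cW,\cH)$, where $B$ is a compact manifold and $A\subset\partial B$ is a compact submanifold of codimension zero. Put $B'=B\cup A\times[0,2]$, with $A\times\{2\}$ glued to $A$, and extend the family so that it is independent of the new coordinate. We will deform the family into $\cW_H$, keeping it fixed on $A\times\{0\}$.

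\smallskip
\emph{Step 1: the boundary.}
Choose disjoint arcs that cut $\partial_+Y$ and $\partial_-Y$ into discs. Push them into a collar on which the whole family equals $f_0$, and make each of them vertical at one point. We call the results \emph{boundary tunnels}. For a Heegaard function they form a trivial tangle in $(V_\pm,\Sigma)$, because $V_\pm$ is $\partial_\pm Y\times I$ with $1$-handles attached. We drill them with parameter $s$ over $A\times\{s\}$ for $s\le1$, and completely over the rest of $B'$. By Lemma~\ref{ops}, the family over $A\times[0,1]$ now lies in $\cW_H$.

Let $X_\pm$ be obtained from the original $V_\pm$ by removing a collar of $\partial_\pm Y$ that contains the boundary tunnels, and rounding corners in a fixed way. After the drilling, the positive side has the following description. Take $X_+$, enlarged by a collar near $\partial Y$. Glue $\partial_+Y\times I$ to it along discs in $\partial_+Y\times\{1\}$, and attach a $1$-handle for each negative boundary tunnel.

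We may choose the collar so that the gluing discs lie over arbitrarily small neighborhoods of a fixed finite subset of $\partial X_+$. Thus a compact family of tangles in $X_+$ whose ends avoid a fixed finite set extends across the collar to a family of disjoint arcs with ends on the surface. The same applies to $X_-$.

\smallskip
\emph{Step 2: shrinking the handlebodies.}
Over $B$ put $N_\pm=X_\pm$, and define it by a function equal to $\mp f$ outside the collar. Over $A$ the manifolds $X_\pm$ are handlebodies, so Lemma~\ref{sweep} provides functions $\rho_\pm$ on them. Over $A\times\{s\}$, for $1\le s\le2$, put $N_\pm=\{\rho_\pm\le c(s)\}$. Here $c$ increases to $c(2)=0$, and $N_\pm$ is empty for $s$ near $1$. We obtain one continuous family of defining functions for each sign.

These functions satisfy the Hessian condition for tameness. At a saddle, the Hessian has opposite signs on vertical and horizontal vectors. At a critical point of $\rho_\pm$, the positive $2$-plane meets every vertical plane. The two finiteness conditions fail only in infinite codimension. By Thom transversality, after a small perturbation of the family and of the fixed data, all the defining functions are tame.

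Choose a family of metrics for which the Laplacian of $\rho_\pm$ is positive at the critical points. This is possible because the condition is convex in the dual metric and can be met at each point. The upward gradient flow then expands volume near the critical set. So the points whose trajectories do not reach $\partial X_\pm$ form a set of measure zero. This set is invariant under the flow, and hence it also has measure zero in the regular part of each level. Consequently, the vertical segments of $N_\pm$ over almost all lines can be prolonged by trajectories to $\partial X_\pm$, and then as in Step~1 to the surface. In this way they become tunnels, marked at the midpoints of the segments. Disjoint segments give disjoint tunnels.

\smallskip
\emph{Step 3: the tunnels.}
Apply Lemma~\ref{columns} to $N_+$ at each point of $B\cup A\times[1,2]$, avoiding the lines whose segments cannot be prolonged. Transversality and the existence of prolongations are open conditions. We get a finite open cover $\{U_i\}$ and finite sets $L_i$, such that the segments over $L_i$ define tunnels over $U_i$ and the conclusion of Lemma~\ref{columns} holds there. The choice is stable under small changes of the lines, so we may take the $L_i$ disjoint.

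Choose functions $\lambda_i$ with values in $[0,1]$, supported in $U_i$, such that $\max_i\lambda_i=1$ everywhere. Next make the same choices for $N_-$, avoiding in addition the finitely many ends of the positive tunnels at each parameter.

Deform the family along all these disjoint tunnels, using the parameter $\lambda_i$ for the tunnels over $L_i$. There are no such tunnels near $A\times\{1\}$, so this matches the family over $A\times[0,1]$. The new family is homotopic to the original one relative to $A\times\{0\}$: first scale the $\lambda_i$ to zero, and then undo Step~1.

\smallskip
\emph{Step 4: the new family lies in $\cW_H$.}
Fix a parameter and consider the positive side. Choose $i$ with $\lambda_i=1$, and let $\tau$ be the tangle over $L_i$. We perturb the defining function of $N_+$ to a regular one. Over $A\times[1,2]$ we do this by moving the level slightly. Over $B$ we replace each original saddle by its closed resolution.

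Let $\tau'$ consist of the other positive tunnels that are drilled or have reached the saddle, together with the short segments of the original saddles that lie on the positive side. The parts of these arcs in $N_+$ are vertical segments. By Lemma~\ref{columns}, the manifold $N_+\setminus\tau$ is a union of handlebodies, and $\tau'$ is trivial in it. By Lemma~\ref{ops}, the complement of $\tau\cup\tau'$ in $N_+$ is $1$-connected relative to its boundary, even if any of the tubes around $\tau'$ are omitted from the boundary. Omitting a tube corresponds to deleting the saddle point.

Over $A\times[1,2]$, perturb $\rho_+$ to a Morse function away from the prolonging trajectories. Its critical points have index at most one. So the complement of the tunnels in $X_+$ is obtained from their complement in $N_+$ by attaching $0$-handles and $1$-handles.

To arrive at the pair $(V_+\setminus S,\Sigma\setminus S)$ of the new function, we glue on $\partial_+Y\times I$ along discs, attach a $1$-handle for each drilled negative tunnel, and delete two discs from the surface for each saddle of the negative side. By Lemma~\ref{ops}, the pair is $1$-connected. The negative side is treated in the same way.
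\end{proof}

\section{Saddles and stabilization}\label{s:stab}

In this section we show that, in the first degree where $R_*$ might be non-zero, drilling a saddle acts as stabilization. Let $Y'=Y_S$, where $S$ is a single saddle. The closed and drilled resolutions define maps
\[
d_0,d_1\colon(\Gamma(Y'),\cH(Y'))\longrightarrow(\Gamma(Y),\cH(Y)).
\]

\begin{proposition}\label{saddle}
Suppose that $R_j$ vanishes for all sutured manifolds and all $j<q$. Then $d_1=t\,d_0$ on $R_q(Y')$.
\end{proposition}

We use two resolutions, in the spirit of \cite{GR3,HV}. By symmetry, we may assume that the annulus in the new boundary sphere lies in $\partial_+Y'$. Choose a rectangle $\alpha\times[0,1]$ in this annulus, where $\alpha$ is an arc joining its two boundary circles. A \emph{fin} is a proper disc in $V_+$ whose boundary consists of an arc $\alpha\times\{u\}$ and an arc $\beta\subset\Sigma$. Disjoint fins are ordered by $u$.

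Removing a neighborhood of one fin gives a sutured manifold $Y''$. It is the complement of a ball in $Y$, and its new boundary sphere carries a single circle of sutures. Choose an interval $I_1$ in this circle, and an interval $I_0\subset P$ next to the base point. A \emph{tether} is an arc $\beta$ in a Heegaard surface of $Y''$ that runs from $I_0$ to $I_1$. Disjoint tethers are ordered by their ends in $I_1$.

A system of disjoint fins, or of disjoint tethers, is \emph{admissible} if removing its neighborhood leaves a Heegaard surface in the remaining sutured manifold.

\begin{lemma}\label{arcs}
For any Heegaard surface, the realization of the semi-simplicial space of admissible systems of fins becomes weakly contractible in the limit under stabilization. The same holds for tethers.
\end{lemma}
\begin{proof}
The components of the space of arc systems are contractible \cite{Gr}. Disjoint curves that are null-homotopic in the handlebody $V_+$ bound disjoint discs, and the space of these discs is contractible \cite{H1,H2}. We may therefore work with the simplicial complex of isotopy classes of arcs $\beta$. In the case of fins, we require that $\alpha\cup\beta$ be null-homotopic in $V_+$. Let $K$ be a finite subcomplex of the admissible complex. Represent its vertices by arcs in general position, so that adjacent vertices are disjoint.

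\smallskip
\emph{Contracting $K$ without admissibility.}
We use surgery as in \cite{H3}. Choose an auxiliary arc $\beta_0$ of the same type, transverse to all the others. For fins it exists because $V_+$ is $\partial_+Y'\times I$ with $1$-handles attached. Suppose that $\beta_0$ meets some of the arcs.

In the case of tethers, follow $\beta_0$ from $I_0$ until it first meets an arc $\beta_v$. Replace the initial part of $\beta_v$ by this piece of $\beta_0$.

In the case of fins, pass to the boundary of the universal cover of $V_+$. It is a planar surface, and the curves $\alpha\cup\beta$ lift to closed, hence separating, curves. Take a shortest subarc $e$ of a lift of $\beta_0$ that has both ends on one lift of some $\beta_v$. A lifted curve that is disjoint from this lift crosses $e$ an even number of times, and so not at all. Hence the interior of $e$ projects to an arc that misses $v$ and its neighbors. It meets $\beta_v$ from the same side at both ends. Replace the part of $\beta_v$ between these ends by $e$. The result again comes from a fin.

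In both cases the new arc can be pushed off $v$ and its neighbors, and it has fewer intersections with $\beta_0$. By induction, $K$ contracts in a finite complex $K'\supset K$ of arcs whose simplices are disjoint, but not necessarily admissible, systems.

\smallskip
\emph{Making systems admissible.}
Given an arc $v$, take a close parallel copy, insert a small bubble at a generic point of it, and let the copy run over the bubble. Call the result $v^\#$. Let $m_\pm$ be the meridians of the bubble in $V_\pm$. For a tether, we let $v^\#$ cross each of $m_+$ and $m_-$ once. For a fin, we let it cross $m_-$ once and miss $m_+$, so that it still comes from a fin.

We claim that an admissible system remains admissible when we add disjoint arcs of the form $v^\#$, each with its own bubble. A path that crosses $v^\#$ can instead go around $m_-$, and this does not change its homotopy class in $V_-$. So the cut surface is connected, and its fundamental group maps onto $\pi_1V_-$. For tethers, the same argument applies to $V_+$. For fins, cutting along the disc removes corresponding free factors $\Z$ from $\pi_1\Sigma$ and $\pi_1V_+$, which preserves surjectivity. This proves the claim.

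Insert one bubble for each vertex of $K'$. By the claim, $v\mapsto v^\#$ maps $K'$ into the admissible complex, and on $K$ this map is contiguous to the inclusion. Thus $K$ has become null-homotopic.

\smallskip
\emph{Moving the bubbles.}
It remains to show that this conclusion does not depend on where the bubbles are inserted, as long as they are off the arcs of $K$. Moving a bubble within a complementary region is an isotopy. Moving it across an arc amounts to replacing a vertex $v$, which passes on one side of the bubble, by a parallel arc $v'$ on the other side. Let $v^\#$ run over this bubble, between $v$ and $v'$. By the claim, both replacements $v\mapsto v^\#$ and $v'\mapsto v^\#$ are contiguities in the admissible complex. As the surface is connected, we can move all the bubbles to the base point.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{saddle}]
We take all spaces in the limit under stabilization. Let $X_p$ be the space of Heegaard functions on $Y'$ with an admissible system of $p+1$ fins. By Lemma~\ref{arcs}, the map $\|X_\bullet\|\to\cH(Y')$ is a weak equivalence.

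The space of systems of discs in $Y'$ attached to the boundary along parallel copies of $\alpha$ is contractible, since they can be shrunk into a collar. Hence $X_p\simeq\cH(Y'_p)$, where $Y'_p$ is the sutured manifold left by a standard system. It differs from $Y'$ by a collar, so $\Gamma(Y'_p)\simeq\Gamma(Y')$. We obtain a spectral sequence with $E^1_{p,j}=R_j(Y'_p)$ that converges to $R_*(Y')$. Its rows $j<q$ vanish. Since $Y'_0=Y''$, the map $R_q(Y'')\to R_q(Y')$ is onto.

Next let $X_p$ be the space of Heegaard functions on $Y''$ with an admissible system of $p+1$ tethers. Let $\Gamma_p$ be the space of the following data:
\begin{itemize}
\item a section $\phi\in\Gamma(Y'')$;
\item $p+1$ disjoint ordered arcs in $Y''$ from $I_0$ to $I_1$, each with a non-zero conormal field $\nu$ that is standard at the ends;
\item along each arc, a homotopy of nowhere zero sections from $\phi$ to $(0,\nu)$, fixed at the ends.
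\end{itemize}
There is an evident map $X_\bullet\to\Gamma_\bullet$. By Lemma~\ref{arcs}, $\|X_\bullet\|\simeq\cH(Y'')$. For fixed $\phi$, every arc admits the additional data, as $S^3$ is simply connected. Moreover, a generic arc is disjoint from any finitely many given arcs. So $\|\Gamma_\bullet\|\simeq\Gamma(Y'')$ by Lemma~\ref{disc}.

The pair $(\Gamma_p,X_p)$ fibers over the space of arcs with conormal fields. Its fiber is the pair $(\Gamma,\cH)$ of the sutured manifold obtained by removing neighborhoods of the arcs. Thus its homology vanishes below degree $q$, and in degree $q$ it is generated by the fibers. It follows that $R_q(Y'')$ is generated by the images of the groups $R_q(Y''')$, where $Y'''$ is obtained by removing a single arc.

Now $Y$ is the union of $Y'''$ and a half-ball, which contains the saddle, the fin and the tether. For the closed resolution, the surface meets this half-ball in a standard disc. For the drilled resolution, it is the same disc with a bubble, because the fin trivializes the tunnel. Sliding the bubble along the tether to the base point shows that $d_1$ and $t\,d_0$ are homotopic on the pair $(\Gamma(Y'''),\cH(Y'''))$.
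\end{proof}

\section{The stable homology theorem}

We can now assemble the results of the preceding sections.

\begin{proof}[Proof of Theorem~\ref{general}]
We argue by induction on $q\ge0$. Assume that $R_j$ vanishes for all sutured manifolds and all $j<q$. Attach to $Y$ an infinite sequence of collars, each containing a bubble, and extend the immersion over them. Take the colimit of the spectral sequences of Lemma~\ref{ss} along this sequence.

By the induction hypothesis, $E^1_{r,j}=0$ for $j<q$, and $E^1_{1,q}$ is generated by the groups $R_q(Y')$. Therefore the kernel of
\[
\iota\colon R_q(Y)\longrightarrow\varinjlim H_q(h\cW,\cW_H)
\]
is generated by the images of the maps $d_1-d_0$. By Proposition~\ref{saddle}, it is contained in $(t-1)R_q(Y)$.

On the other hand, $\iota$ factors through $\varinjlim H_q(h\cW,\cH)$. By Theorem~\ref{hp}, this group equals $\varinjlim H_q(\cW,\cH)$. By Theorem~\ref{deform}, it maps to zero in $\varinjlim H_q(\cW,\cW_H)$. So $\iota=0$, and
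\[
R_q(Y)=(t-1)R_q(Y).
\]
As $t$ is invertible and has degree one, a non-zero element of the form $(t-1)x$ has at least two non-zero homogeneous components. Hence every homogeneous element of $R_q(Y)$ is zero.
\end{proof}

This also proves Theorem~\ref{main}.

\section{Examples}\label{s:ex}

In this section $Y$ is the complement of a ball in a closed manifold $M$. For a Heegaard surface $\Sigma\subset Y$, let $\cG(M,\Sigma)$ be the group of mapping classes of $\Sigma$, relative to the boundary, that extend over both handlebodies.

The group of diffeomorphisms of a handlebody relative to its boundary is contractible \cite{H1,H2}, and the components of $\Diff_\partial(\Sigma)$ are contractible \cite{Gr}. So the stabilizer of $\Sigma$ in $\Diff_\partial(Y)$ is equivalent to the discrete group $\cG(M,\Sigma)$. Hence the components of the homotopy quotient of $\cH(Y)$ by $\Diff_\partial(Y)$ are the spaces $B\cG(M,\Sigma)$.

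\begin{proof}[Proof of Theorem~\ref{goeritz}]
The group $\Diff_\partial(D^3)$ is contractible \cite{H2}, and $S^3$ has only one Heegaard splitting of each genus \cite{Wa}. Thus $\cH_g(S^3)\simeq B\cG_g$. Juxtaposition makes $\coprod\cH_g(S^3)$ a homotopy commutative monoid. By the group completion theorem \cite{MS,R2}, the space $B\cG_\infty^+$ is a component of a loop space. Theorem~\ref{main} now gives a homology isomorphism of simple spaces $B\cG_\infty^+\to\Omega^3_0S^3$, which is a homotopy equivalence. The remaining assertions hold because $\pi_k(S^3)$ is finite for $k>3$ and $\pi_4(S^3)=\Z/2$.
\end{proof}

\begin{corollary}
The ring $H^*(\cH_\infty(M);\Q)$ is the tensor product of an exterior algebra on $b_1(M)$ classes of degree one and a polynomial algebra on $b_1(M)$ classes of degree two. In particular, $\cH_\infty(M)$ is rationally acyclic if and only if $M$ is a rational homology sphere.
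\end{corollary}
\begin{proof}
The space $\Map_0(M,S^3)$ is a connected topological group. Since $S^3$ is rationally $K(\Q,3)$, its only non-zero rational homotopy groups are $H^2(M;\Q)$ in degree one and $H^1(M;\Q)$ in degree two.
\end{proof}

\begin{corollary}
Let $\cG_\infty(M)$ be the colimit of the groups $\cG(M,\Sigma)$ over the successive stabilizations of a Heegaard surface. Its homology is isomorphic to that of the homotopy quotient of a component of $\Gamma(Y)$ by $\Diff_\partial(Y)$.
\end{corollary}
\begin{proof}
The jet map and the stabilization are equivariant with respect to $\Diff_\partial(Y)$. Pass to homotopy quotients in Theorem~\ref{general}.
\end{proof}

\end{document}
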